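\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\eop}{\hfill$\square$\par\medskip}
\newtheorem{de}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{pr}{Proposition}
\newtheorem{them}{Theorem}

\begin{document}
\title{Gluing of representations and rigidity of the full C*-algebras of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Calow and Matthes (\cite{cm}) build geometric objects on quantum principal bundles from local pieces which agree on overlaps. We study a loosely analogous gluing of representations of universal C*-algebras and use it to compute the index group, i.e. the group of components of the invertible elements. The index group of a full free product of finite C*-algebras is the free product of the index groups, and that of the full C*-algebra of a free group $F$ is $F$ itself. This solves the isomorphism problem for these algebras: every discrete group $\Lambda$ with $C^*(\Lambda)\cong C^*(F)$ is isomorphic to $F$. The same holds for the groups $\Z^{n_1}*\dots*\Z^{n_k}$. As an example of the method, every group is realized as the index group of a C*-algebra.
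\end{abstract}
{\small 2020 MSC: 46L05, 46L09, 46L85, 22D25\\
Keywords: group C*-algebra, superrigidity, free product, index group, gluing}

\section{Introduction}
A basic question about an operator algebra built from a group is how much of the group it remembers. Torsion can be forgotten, since all abelian groups of order $n$ have the C*-algebra $\C^n$. A discrete group is called C*-superrigid if every discrete group with an isomorphic C*-algebra is isomorphic to it. For a nonamenable group this is one question for the full C*-algebra and another for the reduced one.

Torsion-free abelian groups are superrigid by \cite{sch}. So are finitely generated torsion-free 2-step nilpotent groups \cite{er} and free nilpotent groups \cite{om}. For the reduced algebra, nonamenable examples have been obtained from the rigidity theory of von Neumann algebras, see \cite{ci}. To our knowledge, both questions have remained open for nonabelian free groups. The space of characters of the full algebra recovers the abelianization and so distinguishes free groups from each other. It does not distinguish a free group from other groups with the same abelianization.

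A candidate for a finer invariant is the index group $\Ind(A)=\pi_0(GL(A))$ of a C*-algebra $A$. In the familiar regular cases, for instance in stable rank one \cite{ri}, it is just $K_1(A)$. It can be nonabelian \cite{yu}, or finite and nontrivial \cite{pa}, and it is natural to ask which groups occur. The classical examples are homotopy sets $[X,U(d)]$ of finite complexes $X$, and these are nilpotent. Since $U(2)$ is not homotopy commutative \cite{ajt}, the index group of $C^*(F_2)$ is nonabelian, whereas $K_1(C^*(F_2))=\Z^2$ \cite{cu}. Recently Toms \cite{to} found a simple algebra for which $\Ind(A)\to K_1(A)$ is not injective. In \cite{pi} the same failure was proved for ${\cal O}_\infty*{\cal O}_\infty$, answering a question of \cite{brr}, and it was suggested that most free products behave in this way. We know of no earlier determination of the index group of $C^*(F_2)$.

In this paper we determine such groups and settle the superrigidity problem for the full C*-algebras of free groups. The method loosely resembles that of \cite{cm}, which builds on \cite{bk} and \cite{cm1}. There, a covering is called complete if all local data which agree on the overlaps come from a global object. Over a complete covering one defines an object on each piece, and the definitions only have to be compared through the transition functions. In this analogy, our local data are the scalar products among finitely many vectors, and the unitary generators play the part of the transition functions.

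The paper is organized as follows. Section \ref{glu} introduces the algebra $A$ obtained from a C*-algebra $D$ by gluing projections to each other with universal unitaries. We prove a completeness property for its representations and translate it into an inequality for invertible matrices. The extension of partial data used here is known for free groups from \cite{mc} and \cite{bt}, and the separation argument is of the kind used in \cite{hm}.

Section \ref{hom} contains the main construction. The inequality covers the invertible matrices of a given complexity by two open pieces, each of which can be deformed to lower complexity. An invariant is defined on both pieces and glued along their overlap. This gives generators and relations for all homotopy classes of invertible matrices over $A$ between projections over $D$. The algebraic model for such a statement is Bergman's theory of coproducts of rings \cite{be}.

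In Section \ref{rig} we obtain
\[
\Ind(D_1*\dots*D_k)=\Ind(D_1)*\dots*\Ind(D_k),\qquad \Ind(C^*(F))=F
\]
for finite C*-algebras $D_i$ and free groups $F$. We then prove that $C^*(\Lambda)\cong C^*(\Gamma)$ implies $\Lambda\cong\Gamma$ whenever $\Gamma$ is free, of any rank, or $\Gamma=\Z^{n_1}*\dots*\Z^{n_k}$. No assumption is made on $\Lambda$. In Section \ref{ex} we construct a C*-algebra with an arbitrarily prescribed index group. The standard facts which we quote, labelled (A1)--(A3) and (B1)--(B5), are stated in the appendix.

Unless the contrary is said, C*-algebras are nonzero and unital, and homomorphisms and representations preserve units. Groups are discrete. Group C*-algebras and free products are the full ones, the latter amalgamated over $\C$. A C*-algebra is finite if all its isometries are unitary.

\section{\label{glu}Gluing of projections and of representations}
Let $D$ be a C*-algebra. An \emph{object} is a projection $x$ in some $M_k(D)$, zero being allowed. If $y\in M_l(D)$ is another object and $B\supset D$ is a C*-algebra, we put $\Hom_B(x,y)=yM_{l\times k}(B)x$. Invertibility and left invertibility refer to the resulting category. A representation of $D$ on $H$ gives Hilbert spaces $H_x=xH^k$. We write $(T_1;T_2)$ for the matrix with $T_1$ placed above $T_2$.

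\begin{de}\label{A}
Let $(a_s,b_s)_{s\in S}$ be a family of pairs of nonzero objects. The glued algebra $A$ is the universal C*-algebra generated by $D$ and the entries of matrices $u_s$ with $u_s^*u_s=a_s$ and $u_su_s^*=b_s$.
\end{de}
Let $S^\pm$ consist of the elements of $S$ and their formal inverses, and put $a_{s^{-1}}=b_s$, $b_{s^{-1}}=a_s$, $u_{s^{-1}}=u_s^*$.

\begin{lem}\label{ext}
Let $D$ be represented on $H$. For each $s\in S$ let $v_s$ be an isometry from a finite-dimensional subspace of $H_{a_s}$ into $H_{b_s}$. Then there is a representation of $A$, faithful on $D$, which contains $H$ as a $D$-subrepresentation and in which each $u_s$ extends $v_s$.
\end{lem}
Proof: Add to $H$ so many copies of a faithful representation of $D$ that all the spaces $H_{a_s}$ and $H_{b_s}$ acquire the same infinite dimension. The orthogonal complements of the domain and range of $v_s$ then have equal dimension, so $v_s$ extends to a unitary. Now apply the universal property.\eop

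In particular $D\subset A$. We fix an object $x$. The next definition records how a polynomial in the $u_s$ is applied to a vector, one generator at a time.

\begin{de}\label{frame}
A frame of length $n\geq0$ is a sequence $(s_j,X_j)_{j=1,\dots,n}$ with $s_j\in S^\pm$ and $X_j\in\Hom_D(w_{j-1},a_{s_j})$, where $w_0=x$ and $w_j=w_{j-1}\oplus b_{s_j}$. It determines matrices $E_j\in\Hom_A(x,w_j)$ by
\[
E_0=1_x,\qquad E_j=(E_{j-1};\,u_{s_j}X_jE_{j-1}).
\]
A column with target $y$ is an element $T\in\Hom_D(w_n,y)$. Its value is $\bar T=TE_n\in\Hom_A(x,y)$. The column is regular if its value is invertible.
\end{de}
A column of an initial part of the frame is regarded as a column of the whole frame which vanishes on the later summands of $w_n$. This does not change its value. Let $Y_0,\dots,Y_n$ be the coordinate projections of $w_n$. Then $\bar Y_0=1_x$ and $\bar Y_j=u_{s_j}\bar X_j$.

For $t\in S^\pm$, a \emph{$t$-pair} is a complex linear combination of the pairs $(X_j,Y_j)$ with $s_j=t$ and the pairs $(Y_j,X_j)$ with $s_j=t^{-1}$. The $t$-pairs $(X',Y')$ form a finite-dimensional space and satisfy $\bar Y'=u_t\bar X'$.

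\medskip\noindent
Remark: The products $g_ku_{t_k}g_{k-1}\cdots u_{t_1}g_0$, with composable matrices $g_i$ over $D$, span a dense subspace of $\Hom_A(x,y)$. We call its elements polynomials. Appending the steps $(t_1,g_0Y_0)$, $(t_2,g_1Y_{n+1}),\dots$ to a frame makes such a product the value of a column. Hence any frame can be prolonged so that finitely many given polynomials become values.

\medskip
For the rest of this section, fix a frame of length $n\geq1$ and write $s=s_n$, $b=b_s$, $X=X_n$, $Y=Y_n$. Columns and pairs belonging to the first $n-1$ steps are called \emph{old}. Each column with target $y$ has a unique decomposition
\[
T=T_0+\tau Y,\qquad T_0\mbox{ old},\quad\tau\in\Hom_D(b,y).
\]
Given a representation of $A$ on $H$ and a nonzero $(\xi,\eta)\in H_x\oplus H_b$, we call
\[
\zeta=(E_{n-1}\xi;\eta)\in H_{w_n}
\]
a \emph{test vector}. Thus $T\zeta=\bar T_0\xi+\tau\eta$. The vector $\eta$ need not be equal to $\bar Y\xi$.

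A \emph{multiplier} is an $s$-pair of the form
\[
m=(X_m,Y_m)=\mu(X,Y)+(R',R),\qquad\mu\in\R,\quad(R',R)\mbox{ an old $s$-pair}.
\]
Note that $X_m$ is old. We associate to $m$ the quadratic form
\begin{equation}\label{q}
q_m(\zeta)=\mu\left(\|\eta\|^2-\|\bar X\xi\|^2\right)+2\re\left(\langle\eta,\bar R\xi\rangle-\langle\bar X\xi,\bar R'\xi\rangle\right),
\end{equation}
which is real linear in $m$. From $\|\bar R\xi\|=\|\bar R'\xi\|$ one obtains
\begin{equation}\label{q2}
\mu\,q_m(\zeta)=\|Y_m\zeta\|^2-\|X_m\zeta\|^2.
\end{equation}
The forms $q_m$ compare scalar products on the two sides of $u_s$. The following completeness property says that their agreement is the only condition for gluing.

\begin{pr}\label{compl}
Let $\zeta$ be a test vector with $q_m(\zeta)=0$ for all multipliers $m$. Then $\xi\neq0$, and there is another representation of $A$, containing $H$ as a $D$-subrepresentation, in which $E_n\xi=\zeta$.
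\end{pr}
Proof: The hypothesis means that $\|\eta\|=\|\bar X\xi\|$ and that $\langle\eta,\bar R\xi\rangle=\langle\bar X\xi,\bar R'\xi\rangle$ for all old $s$-pairs. So $\xi=0$ would force $\eta=0$. Scalar products among old pairs are preserved by the given representation. Hence, for every $t\in S^\pm$, the assignment $X'\zeta\mapsto Y'\zeta$ on $t$-pairs is a well defined isometry between finite-dimensional spaces. The isometries for $t$ and $t^{-1}$ are inverse to each other. Extend them by Lemma \ref{ext}. In the new representation $u_{s_j}X_j\zeta=Y_j\zeta$ for all $j$. By induction on $j$, the vector $E_j\xi$ is the component of $\zeta$ in $H_{w_j}$.\eop

\begin{de}
A multiplier $m$ is admissible for a column $T$ if $\|T\zeta\|^2>q_m(\zeta)$ for all test vectors in all representations of $A$.
\end{de}

\begin{pr}\label{adm}
Every regular column has an admissible multiplier. For fixed $T$ the admissible multipliers form a convex set, and admissibility is an open condition on $(T,m)$.
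\end{pr}
Proof: As functions of $(\xi,\eta)$, the forms $\|T\zeta\|^2$ and $q_m(\zeta)$ are given by selfadjoint elements $P_T\geq0$ and $Q_m$ of the C*-algebra $\Hom_A(x\oplus b,x\oplus b)$. They depend continuously on $T$ and $m$. By (A1), admissibility means that $P_T-Q_m$ lies in the open convex cone of positive invertible elements. This gives convexity and openness.

Suppose that the affine space of all $P_T-Q_m$ misses this cone. The Hahn--Banach theorem gives a state $\omega$ with $\omega(P_T-Q_m)\leq0$ for all $m$. Hence $\omega(Q_m)=0$ for all $m$, and $\omega(P_T)=0$. By (A1) there is a test vector with $T\zeta=0$ on which all $q_m$ vanish. In the representation of Proposition \ref{compl} we have $\bar T\xi=T\zeta=0$ and $\xi\neq0$. So $T$ is not regular.\eop

\section{\label{hom}Homotopy classes of invertible matrices}
For $B=D$ or $B=A$, let ${\cal G}(B)$ be the groupoid on our objects whose arrows $x\to y$ are the path components of the set of invertible elements of $\Hom_B(x,y)$. We use the same letter for a matrix over $D$ and its class in ${\cal G}(D)$.

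\begin{de}\label{Pi}
The groupoid $\Pi$ is obtained from ${\cal G}(D)$ by adjoining an arrow $s_z:a_s\oplus z\to b_s\oplus z$ for each $s\in S^\pm$ and each object $z$, subject to
\begin{align}
(s^{-1})_z&=(s_z)^{-1},\label{r0}\\
(1\oplus g)\,s_z&=s_{z'}\,(1\oplus g)&&\mbox{for $g:z\to z'$ in ${\cal G}(D)$},\label{r1}\\
t^{(1)}s^{(2)}&=s^{(2)}t^{(1)}&&\mbox{from $a_t\oplus a_s\oplus z$ to $b_t\oplus b_s\oplus z$}.\label{r2}
\end{align}
Here $t^{(1)}$ stands for the arrow $t_{z'}$ with the appropriate $z'$. The arrow $s^{(2)}:c\oplus a_s\oplus z\to c\oplus b_s\oplus z$ is $s_{c\oplus z}$ composed on both sides with the exchange of the first two summands.
\end{de}
The matrices $u_s\oplus1_z$ satisfy these relations. So there is a functor $\Phi:\Pi\to{\cal G}(A)$ which sends $s_z$ to the class of $u_s\oplus1_z$ and is induced on ${\cal G}(D)$ by the inclusion. We construct its inverse on one frame at a time.

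\begin{pr}\label{nu}
For every frame one can assign to each regular column $T$ with target $y$ an arrow $\nu(T):x\to y$ of $\Pi$, in such a way that:
\begin{itemize}
\item[(a)] $\nu$ is locally constant;
\item[(b)] $\nu(Y_0)=1$, and $\nu(hT)=h\,\nu(T)$ for $h$ invertible over $D$;
\item[(c)] $\Phi(\nu(T))$ is the class of $\bar T$;
\item[(d)] $\nu(Y';T')=t_z\,\nu(X';T')$ whenever $(X',Y')$ is a $t$-pair, $T'$ has target $z$, and $(X';T')$ is regular.
\end{itemize}
\end{pr}
Remark: The values of the two columns in (d) differ by the unitary $u_t\oplus1_z$, so one is regular if and only if the other is. By (a), $\nu$ is unchanged if an entry of a column is multiplied by a nonzero scalar, or if one entry is subtracted from another with the same target.

\medskip
The proof rests on two deformations, for which we keep the notation of Section \ref{glu}.

\begin{lem}\label{def}
Let $T=T_0+\tau Y$ be regular with target $y$, and let $m$ be admissible for $T$.
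\begin{itemize}
\item[(i)] If $\mu<0$, the segment from $T$ to the old column
\[
T_-=T-\mu^{-1}\tau Y_m=T_0-\mu^{-1}\tau R
\]
consists of regular columns.
\item[(ii)] If $\mu\geq0$, there are an object $z$ and an invertible $g\in\Hom_D(y,b\oplus z)$ with $g\tau=(1;0)$. For any such $g$ one has $gT=(Y+Z;T_2)$ with $Z$ and $T_2$ old, and the segment from $gT$ to $(Y_m;T_2)$ consists of regular columns.
\end{itemize}
\end{lem}
Proof of the lemma: By (A2) it suffices to show that the values of the columns on each segment are injective in every representation.

(i) Let $\xi\neq0$ and $0\leq\theta\leq1$. Take the test vector with $\eta=\bar Y\xi-\theta\mu^{-1}\bar Y_m\xi$. Then $T\zeta$ is the value of $T-\theta\mu^{-1}\tau Y_m$ applied to $\xi$. Moreover,
\[
Y_m\zeta=(1-\theta)\bar Y_m\xi,\qquad\|X_m\zeta\|=\|\bar Y_m\xi\|.
\]
Since $\mu<0$, (\ref{q2}) gives $q_m(\zeta)\geq0$. Admissibility now yields $T\zeta\neq0$.

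(ii) Test vectors with $\xi=0$ give $\|\tau\eta\|^2>\mu\|\eta\|^2\geq0$. By (A2), $\tau^*\tau$ is invertible over $D$. One can therefore take
\[
z=y-\tau(\tau^*\tau)^{-1}\tau^*,\qquad g=((\tau^*\tau)^{-1}\tau^*;\,z).
\]
For any $g$ with $g\tau=(1;0)$, the column $gT$ has the stated form. To prove injectivity we need only consider $\xi\neq0$ with $\bar T_2\xi=0$. Put $v=(\bar Y+\bar Z)\xi$ and take $\eta=-\bar Z\xi=\bar Y\xi-v$. Then $T\zeta=0$, so $q_m(\zeta)<0$. Inserting $\|\bar X\xi\|=\|\bar Y\xi\|$ and $\langle\bar X\xi,\bar R'\xi\rangle=\langle\bar Y\xi,\bar R\xi\rangle$ into (\ref{q}), we find
\[
q_m(\zeta)=\mu\|v\|^2-2\re\langle v,\bar Y_m\xi\rangle.
\]
Thus $\re\langle v,\bar Y_m\xi\rangle>0$, and no convex combination of $v$ and $\bar Y_m\xi$ vanishes.\eop

\noindent
Proof of the proposition: We use induction on the length $n$. For $n=0$ a regular column is invertible over $D$ by (A2), and we let $\nu(T)$ be its class. Condition (d) is void, since the only $t$-pair is zero and $(0;T')$ is not regular when $a_t\neq0$.

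Now suppose that $\nu$ has been defined on old columns. For a regular $T$ and an admissible $m$ put, in the notation of Lemma \ref{def},
\begin{equation}\label{nudef}
\nu(T,m)=\begin{cases}\nu(T_-)&\mbox{if }\mu<0,\\ g^{-1}s_z\,\nu(X_m;T_2)&\mbox{if }\mu\geq0.\end{cases}
\end{equation}
The columns on the right are old and regular. The second expression does not depend on $g$. Indeed, another choice $g'$ satisfies
\[
g'g^{-1}=\begin{pmatrix}1&*\\0&g_2\end{pmatrix}
\]
with $g_2$ invertible. This matrix has the same class as $1\oplus g_2$, and $T_2$ is replaced by $g_2T_2$. The claim follows from (\ref{r1}) and from (b) for old columns.

We show that $\nu(T,m)$ is locally constant in $(T,m)$. Where $\mu<0$ this follows from (a) for old columns. Near a point with $\mu\geq0$ and a chosen $g_0$, write $g_0\tau=(\alpha;\beta)$, with $\alpha$ close to $1$. Then
\[
g=\begin{pmatrix}\alpha&0\\ \beta&1\end{pmatrix}^{-1}g_0
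\]
is a continuous choice of $g$ with constant $z$. So the second expression in (\ref{nudef}) is locally constant on the set $\mu\geq0$.

It remains to compare the two expressions near a point with $\mu=0$. We mark the data of this point by a superscript $0$. Its multiplier is an old pair $(R'^{\,0},R^0)$, and $(R^0;T_2^0)$ is regular by Lemma \ref{def}. At nearby points with $\mu<0$ we have $gT_-=(Z-\mu^{-1}R;T_2)$. Multiplying the first entry by $-\mu$ gives $(R-\mu Z;T_2)$, which is close to $(R^0;T_2^0)$. Hence (a), (b) and (d) for old columns give
\[
\nu(T_-)=g_0^{-1}\nu(R^0;T_2^0)=g_0^{-1}s_z\,\nu(R'^{\,0};T_2^0).
\]
This is the required agreement on the overlap.

By Proposition \ref{adm}, $\nu(T):=\nu(T,m)$ is therefore defined for every regular $T$, does not depend on $m$, and satisfies (a). If $T$ is old, then $\tau=0$, so $\mu<0$ and $T_-=T$. Thus the new $\nu$ extends the old one. If $h$ is invertible over $D$, a small positive multiple of $m$ is admissible for $hT$. Then (b) follows from (\ref{nudef}), with $gh^{-1}$ in place of $g$. Property (c) follows from Lemma \ref{def} and the induction hypothesis.

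We turn to (d), beginning with a special case. Let $(\hat X,\hat Y)$ be the sum of $(X,Y)$ and an old $s$-pair. Let $T_2$ be old with target $z$, and let $(\hat X;T_2)$ be regular. For $m=\frac12(\hat X,\hat Y)$, formula (\ref{q2}) gives
\[
\|(\hat Y;T_2)\zeta\|^2-q_m(\zeta)=\tfrac12\|\hat Y\zeta\|^2+\tfrac12\|\hat X\zeta\|^2+\|T_2\zeta\|^2.
\]
If this vanishes, the last two terms force $\xi=0$, and then the first forces $\eta=0$. So $m$ is admissible for $(\hat Y;T_2)$, and (\ref{nudef}) with $g=1$ gives
\begin{equation}\label{spec}
\nu(\hat Y;T_2)=s_z\,\nu(\hat X;T_2).
\end{equation}

In the general case, (\ref{r0}) allows us to replace $(t,X',Y')$ by $(t^{-1},Y',X')$. We may also rescale the pair. Hence we may assume that either $(X',Y')$ is old, or $t=s$ and $(X',Y')-(X,Y)$ is old. In both cases $X'$ is old.

By openness, $(X';T')$ has an admissible multiplier with $\mu\neq0$. The coefficient of $Y$ in this column has the form $(0;\tau')$. If $\mu<0$, the deformation of Lemma \ref{def} changes only $T'$ and makes it old. If $\mu>0$, then $\tau'$ is left invertible, and we choose an invertible $g'$ over $D$ with $g'\tau'=(1;0)$. By (b) and (\ref{r1}) we may replace $T'$ by $g'T'$. We then apply Lemma \ref{def}(ii), with $g$ the exchange of the first two summands. Again only $T'$ is changed, and after rescaling it becomes $(\hat Y;T_2)$, where $(\hat X,\hat Y)=\mu^{-1}m$ and $T_2$ is old. In either case both columns in (d) stay regular throughout, so neither side of (d) changes.

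If $T'$ is old, (d) is the induction hypothesis or (\ref{spec}). Finally, let $T'=(\hat Y;T_2)$. If $(X',Y')$ is old, then (\ref{spec}), (b) and the induction hypothesis give
\[
\nu(Y';\hat Y;T_2)=s^{(2)}\nu(Y';\hat X;T_2)=s^{(2)}t^{(1)}\nu(X';\hat X;T_2).
\]
Otherwise $t=s$ and $(X'-\hat X,Y'-\hat Y)$ is an old pair. The same computation then gives
\[
\nu(Y';\hat Y;T_2)=\nu(Y'-\hat Y;\hat Y;T_2)=s^{(2)}t^{(1)}\nu(X'-\hat X;\hat X;T_2)=s^{(2)}t^{(1)}\nu(X';\hat X;T_2).
\]
By (\ref{r2}) and (\ref{spec}), the right hand side equals $t^{(1)}\nu(X';\hat Y;T_2)$ in both cases.\eop

\begin{them}\label{main}
The functor $\Phi:\Pi\to{\cal G}(A)$ is an isomorphism of groupoids.
\end{them}
Proof: Every component of the invertible elements of $\Hom_A(x,y)$ contains a polynomial, and this is the value of a column in some frame. By (c), $\Phi$ is surjective.

Let $\gamma:x\to x$ be a word in the generators of $\Pi$ with $\Phi(\gamma)=1$. We build a frame and a column $T_\gamma$ by reading $\gamma$ from the right, starting with $Y_0$. For a letter $h$ from ${\cal G}(D)$ we multiply the current column by $h$. For a letter $t_z$ we write the current column as $(X';T')$, append the step $(t,X')$, and replace $X'$ by the new coordinate projection. Then $\bar T_\gamma$ represents $\Phi(\gamma)$. By (b) and (d), $\nu(T_\gamma)=\gamma$ in every prolongation of this frame.

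Since $\Phi(\gamma)=1$, there is a polygonal path of invertible elements from $\bar T_\gamma$ to $1_x$ whose vertices are polynomials. Prolong the frame so that all vertices are values. Linear interpolation lifts the path to a path of regular columns from $T_\gamma$ to $Y_0$. By (a) and (b), $\gamma=\nu(Y_0)=1$.\eop

\section{\label{rig}Free products and rigidity of group C*-algebras}
\begin{them}\label{free}
(i) For finite C*-algebras $D_1,\dots,D_k$ the natural homomorphism
\[
\Ind(D_1)*\dots*\Ind(D_k)\lra\Ind(D_1*\dots*D_k)
\]
is an isomorphism.\\
(ii) Let $\Gamma$ be a free group, or let $\Gamma=\Z^{n_1}*\dots*\Z^{n_k}$. Then the natural homomorphism $\Gamma\to\Ind(C^*(\Gamma))$ is an isomorphism.
\end{them}
Proof: (i) Let $D=D_1\oplus\dots\oplus D_k$, and let $p_i$ be the unit of $D_i$. Take $S=\{2,\dots,k\}$, $a_s=p_1$ and $b_s=p_s$. By the universal properties, $A\cong M_k(D_1*\dots*D_k)$. Here $D_i$ sits in the $i$-th diagonal position and $u_s$ is the matrix unit $e_{s1}$. By Theorem \ref{main}, the index group in question is the group of arrows $p_1\to p_1$ in $\Pi$.

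Consider the objects which are isomorphic over $D$ to one of the $p_i$. The $p_i$ are finite, central and mutually orthogonal. So such an object can have the form $a_t\oplus z$ only if $z=0$. It follows that these objects form a component of $\Pi$, and that no relation (\ref{r2}) occurs in it. Relations (\ref{r0}) and (\ref{r1}) merely reduce the adjoined generators to one arrow $p_1\to p_s$ for each $s\in S$. Up to equivalence, the component thus consists of the groups $\Ind(D_i)$, joined freely by the edges of a tree. Its group at $p_1$ is their free product.

(ii) If $\Gamma$ is free on $S$, take $D=\C$ and $a_s=b_s=1$, so that $A=C^*(\Gamma)$. As in (i), the component of the object $1$ has one generator for each $s\in S$ and no relation. The other case follows from (i) and (B1).\eop

\noindent
Remark: By (i), a free product of two finite C*-algebras with nontrivial index groups has a nonabelian index group. It is therefore not $K_1$-injective, as suggested in \cite{pi}.

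\medskip
For $\Gamma$ as in (ii) and any group $\Lambda$, a homomorphism $\alpha:C^*(\Lambda)\to C^*(\Gamma)$ now induces a homomorphism of groups
\[
\alpha_\#:\Lambda\lra\Ind(C^*(\Lambda))\lra\Ind(C^*(\Gamma))=\Gamma.
\]
\begin{lem}\label{ab}
If $\alpha$ induces a bijection of the spaces of characters, then $\alpha_\#$ induces an isomorphism $\Lambda^{\ab}\to\Gamma^{\ab}$.
\end{lem}
Proof: By assumption, $\alpha$ induces an isomorphism $C^*(\Lambda^{\ab})\to C^*(\Gamma^{\ab})$ of the maximal commutative quotients. Their spectra are connected, so $\Lambda^{\ab}$ is torsion-free. By (B1), their index groups are $\Lambda^{\ab}$ and $\Gamma^{\ab}$. By naturality, the resulting isomorphism is the map induced by $\alpha_\#$.\eop

\begin{them}\label{rigid}
Let $\Gamma$ be a free group of any rank, or let $\Gamma=\Z^{n_1}*\dots*\Z^{n_k}$. If $\Lambda$ is any group and $\alpha:C^*(\Lambda)\to C^*(\Gamma)$ is an isomorphism, then $\alpha_\#:\Lambda\to\Gamma$ is an isomorphism.
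\end{them}
Proof: Put $\Gamma'=\alpha_\#(\Lambda)$. Of the two maps $\Lambda^{\ab}\to\Gamma'^{\,\ab}\to\Gamma^{\ab}$ the first is surjective, and their composite is bijective by Lemma \ref{ab}. So both are bijective. If $\Gamma$ is free, so is $\Gamma'$. In the other case $\Gamma'$ is a free product of free abelian groups by (B4), and their total rank is finite because $\Gamma'^{\,\ab}\cong\Gamma^{\ab}$. Thus Theorem \ref{free}(ii) also applies to $\Gamma'$.

Let $\pi:C^*(\Lambda)\to C^*(\Gamma')$ be induced by the surjection $\Lambda\to\Gamma'$, and put
\[
\beta=\pi\circ\alpha^{-1}:C^*(\Gamma)\lra C^*(\Gamma').
\]
This homomorphism is surjective and induces a bijection on characters. By Lemma \ref{ab}, $\beta_\#:\Gamma\to\Gamma'$ is bijective on abelianizations. Composition with $\beta$ gives injective continuous maps of compact spaces
\[
\beta_d:\Hom(\Gamma',U(d))\lra\Hom(\Gamma,U(d)),\qquad d\geq1.
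\]
It suffices to prove that every $\beta_d$ is surjective. For then all finite-dimensional representations of $C^*(\Gamma)$ vanish on $\ker\beta$, and $\beta$ is injective by (B2). Hence $\pi$ is injective, and $\Lambda\cong\Gamma'$. Theorem \ref{free}(ii) now applies to $\Lambda$ as well, and it identifies $\alpha_\#$ with the isomorphism $\Ind(\alpha)$.

First let $\Gamma$ and $\Gamma'$ be free, with bases $S$ and $S'$. Let $S_0\subset S$ be finite. For each $s\in S_0$, the elements $\beta(s)$ and $\beta_\#(s)$ are joined by a path of unitaries in $C^*(\Gamma')$. Therefore the map $U(d)^{S'}\to U(d)^{S_0}$ obtained from $\beta_d$ is homotopic to the map given by the words $\beta_\#(s)$. The vectors of exponent sums of these words are linearly independent. So they have a nonzero minor, indexed by some $S_0'\subset S'$ with $|S_0'|=|S_0|$. Set all coordinates outside $S_0'$ equal to $1$. By (B3) the resulting map $U(d)^{S_0'}\to U(d)^{S_0}$ has nonzero degree and is onto. Hence the compact image of $\beta_d$ is dense in $U(d)^S$, and $\beta_d$ is surjective.

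Now let $\Gamma=\Z^{n_1}*\dots*\Z^{n_k}$. We first check that $\Gamma'\cong\Gamma$. Both $\beta_\#$ and the inclusion $\Gamma'\to\Gamma$ are injective on abelianizations, hence on each abelian free factor. By (B4), each of them carries every noncyclic factor into a conjugate of a noncyclic factor. Passing to abelianizations, we see that the noncyclic factors of $\Gamma$ and of $\Gamma'$ have the same total rank. Consequently every noncyclic factor on either side receives at least one from the other side. So their numbers agree, each receives exactly one, and corresponding ranks are equal. The numbers of cyclic factors then agree too.

We may therefore regard $\beta_d$ as an embedding of
\[
V=\Hom(\Gamma,U(d))=\prod_i\Hom(\Z^{n_i},U(d))
\]
into itself. This is a compact real algebraic set. Let $V^\circ$ be the open semialgebraic subset on which each factor $\Z^{n_i}$ acts with $d$ distinct characters. It is dense, as one sees by diagonalizing and perturbing the characters. Each factor of $V^\circ$ is a bundle of flag manifolds over the connected space of $d$-element subsets of a torus. So $V^\circ$ is a connected manifold, of dimension $N$ say.

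By (B5), $\dim(V\setminus V^\circ)<N$ and $H^N(V;\Z/2)\neq0$. Let $K$ be a proper closed subset of $V$. Then $K\cap V^\circ$ is a proper closed subset of $V^\circ$. In the exact sequence
\[
H_c^N(K\cap V^\circ;\Z/2)\lra H^N(K;\Z/2)\lra H^N(K\setminus V^\circ;\Z/2)
\]
the left term vanishes by (B5), and the right term for reasons of dimension. So $K$ is not homeomorphic to $V$, and $\beta_d$ is surjective.\eop

\section{\label{ex}Example}
In the preceding section the relations (\ref{r2}) did not occur. We now choose gluing data for which they reproduce the 2-cells of a given complex.

Let $D$ be commutative and finite-dimensional. Up to isomorphism, an object is then a vector of nonnegative multiplicities of the minimal projections. Between two isomorphic objects ${\cal G}(D)$ has exactly one arrow. Thus $\Pi$ is equivalent to the fundamental groupoid of the following square complex $\Sigma$. Its vertices are the multiplicity vectors. There is an edge from $a_s+z$ to $b_s+z$ for each $s\in S$ and each vertex $z$. For $s,t\in S$ there is a square at $a_s+a_t+z$, expressing that $s$ and $t$ may be applied in either order. This is a commutative version of the Squier complex used in \cite{gs}. Encoding a simplicial complex by shared resources, as we do below, is an idea from concurrency theory, cf. \cite{zi}.

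\begin{them}\label{real}
For every group $G$ there is a C*-algebra $B$ with $\Ind(B)\cong G$. If $G$ is countable, $B$ can be chosen separable.
\end{them}
Proof: Choose a simplicial complex $\Delta$ with a vertex $o$ such that $\pi_1(\Delta,o)\cong G$, countable if $G$ is. After a barycentric subdivision, the simplices of $\Delta$ are exactly the nonempty finite sets of pairwise adjacent vertices. Let $I$ be a finite set of vertices containing $o$, and let $\Delta_I$ be the full subcomplex on $I$.

Let $D_I$ be the commutative algebra with minimal projections $e_v$ and $f_v$ for $v\in I$, $c_{vw}=c_{wv}$ for each pair of distinct nonadjacent $v,w\in I$, and one further projection $r$. Sums involving $c_{vw}$ run over nonadjacent pairs only. Let $A_I$ be the glued algebra for $S=I$ and
\[
a_v=e_v+\sum_wc_{vw},\qquad b_v=f_v+r.
\]
For $\sigma\subset I$ consider the integer vector
\[
x_I(\sigma)=\sum_{v\in I\setminus\sigma}e_v+\sum_{v\in\sigma}f_v+\sum_{\{v,w\}}\bigl(1-|\sigma\cap\{v,w\}|\bigr)c_{vw}+(|\sigma|-1)r.
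\]
It is nonnegative exactly when $\sigma$ is a simplex. For a simplex $\sigma$ one reads off the following.
\begin{itemize}
\item $x_I(\sigma)\geq a_v$ if and only if $v\notin\sigma$ and $\sigma\cup\{v\}$ is a simplex. The corresponding edge ends at $x_I(\sigma\cup\{v\})$.
\item $x_I(\sigma)\geq b_v$ if and only if $v\in\sigma$ and $|\sigma|\geq2$. The corresponding edge starts at $x_I(\sigma\setminus\{v\})$.
\item $x_I(\sigma)\geq a_v+a_w$ if and only if $v$ and $w$ are distinct, lie outside $\sigma$, and $\sigma\cup\{v,w\}$ is a simplex.
\end{itemize}
So these vertices span a union of components of $\Sigma$. Its cells correspond to the pairs of simplices $\sigma\subset\sigma'$ with $|\sigma'\setminus\sigma|\leq2$. This is the 2-skeleton of the cubical subdivision of $\Delta_I$, which has one cube for each pair $\sigma\subset\sigma'$.

The vector $p_I=x_I(\{o\})$ has all multiplicities at most one, so it is a projection in $D_I$. For $B_I=p_IA_Ip_I$, Theorem \ref{main} gives
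\begin{equation}\label{fin}
\Ind(B_I)\cong\pi_1(\Delta_I,o).
\end{equation}

For $I\subset J$ define a homomorphism $D_I\to D_J$, in general nonunital, by
\[
e_v\longmapsto e_v+\sum_{w\in J\setminus I}c_{vw},
\]
the other minimal projections going to those of the same name. It sends $a_v$ to $a_v$ and $b_v$ to $b_v$. Hence it extends to $A_I\to A_J$ with $u_v\mapsto u_v$. These maps are compatible with composition.

The image of $x_I(\sigma)$ is $x_J(\sigma)-p_{IJ}$, where
\[
p_{IJ}=\sum_{w\in J\setminus I}e_w+\sum_{\{w,w'\}\subset J\setminus I}c_{ww'}
\]
does not depend on $\sigma$. In particular $B_I$ is mapped into $B_J$. We obtain an inductive system of unital homomorphisms
\[
B_I\oplus\C\lra B_J\oplus\C,\qquad(T,\lambda)\longmapsto(T+\lambda p_{IJ},\lambda).
\]
The unitary belonging to an edge loop of $\Delta_I$ is carried to the one belonging to the same loop in $\Delta_J$. So under (\ref{fin}) the induced map of index groups comes from the inclusion $\Delta_I\subset\Delta_J$. By (A3), the inductive limit $B$ satisfies $\Ind(B)\cong\pi_1(\Delta,o)\cong G$. It is separable if $\Delta$ is countable.\eop

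\section{Final remarks}
We have computed the index groups of glued algebras and used them to recover a free group from its full C*-algebra. We end with some limitations and open questions.

\medskip\noindent
1. Theorem \ref{rigid} does not settle the problem for reduced C*-algebras. The algebra $C^*_r(F_n)$ has stable rank one \cite{dhr}, so its index group is abelian \cite{ri}. Proposition \ref{compl} depends on having all representations available.

\medskip\noindent
2. It would be interesting to know for which other torsion-free groups the map $\Gamma\to\Ind(C^*(\Gamma))$ is bijective. Surface groups and right-angled Artin groups are natural cases to try. Lemma \ref{ext} has no evident analogue for them.

\medskip\noindent
3. We do not know whether the algebra in Theorem \ref{real} can be chosen simple or nuclear.

\section{Appendix}
Here we state the known results used above.

\subsection{Invertible matrices}
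(A1) Every state of $\Hom_A(x,x)$ is given by a unit vector of $H_x$, for some representation of $A$ on $H$. To see this, extend the state to $M_k(A)$ by compression and apply the GNS construction.

\medskip\noindent
(A2) An element $T\in\Hom_A(x,y)$ is left invertible if and only if $T^*T$ is invertible. By (A1), this holds if and only if $T$ is injective in every representation. A matrix over $D$ which is invertible or left invertible over $A$ is so over $D$, by spectral permanence. Along a path of left invertible elements the projection $y-T(T^*T)^{-1}T^*$ varies continuously. So if one member of the path is invertible, all are.

\medskip\noindent
(A3) By polar decomposition, $\Ind(A)$ is also the group of components of the unitary group. The functor $\Ind$ commutes with inductive limits of unital homomorphisms.

\subsection{Groups and their representations}
(B1) The dual of an abelian group $L$ is connected if and only if $L$ is torsion-free. In that case every continuous circle-valued function on the dual is homotopic to exactly one character \cite{vk}. In other words, $L\to\Ind(C^*(L))$ is an isomorphism.

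\medskip\noindent
(B2) The finite-dimensional representations of $C^*(\Gamma)$ separate points if $\Gamma$ is free of finite rank \cite{ch}. This property passes to full free products \cite{el}, so it holds for $\Z^{n_1}*\dots*\Z^{n_k}$. It also holds for free groups of infinite rank, since their algebras retract onto subalgebras belonging to finite rank whose union is dense.

\medskip\noindent
(B3) A map $U(d)^n\to U(d)^n$ given by $n$ words in $n$ variables has degree $(\det M)^d$, where $M$ is the matrix of exponent sums \cite{gr}.

\medskip\noindent
(B4) A subgroup of a free product is the free product of a free group and conjugates of subgroups of the factors (Kurosh's theorem, see \cite{ls}). In particular, a noncyclic abelian subgroup is conjugate into a factor.

\medskip\noindent
(B5) Cohomology is \v{C}ech cohomology. A compact real algebraic set of dimension $N$ has a nonzero fundamental class modulo 2, and a nowhere dense semialgebraic subset of it has dimension less than $N$ \cite{bcr}. A proper closed subset $C$ of a connected $N$-manifold without boundary has $H^N_c(C;\Z/2)=0$, by Poincar\'e duality.

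\end{document}
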